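\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem*{wtw}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newtheorem*{rems}{Remarks}
\newtheorem*{que}{Question}

\newcommand{\Z}{\mathbb Z}
\newcommand{\asdim}{\operatorname{asdim}}
\newcommand{\vcd}{\operatorname{vcd}}
\newcommand{\supp}{\operatorname{supp}}

\title{Asymptotic dimension and ideal boundary of nonpositively curved groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the asymptotic dimension of a CAT(0), systolic or automatic group $G$ is either infinite or equal to the top degree of $H^*(G;\Z G)$. For a CAT(0) group this degree is the dimension of the ideal boundary plus one. This determines the asymptotic dimension of all cocompactly cubulated groups, and shows that for every finitely generated Coxeter group it equals the virtual cohomological dimension.
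\end{abstract}

\maketitle

\section{Introduction}

Asymptotic dimension was defined by M. Gromov \cite{Gr} as a large scale counterpart of the covering dimension. For a group $G$ of type $FP_\infty$ it is bounded from below by
$$
n(G)=\sup\{i \mid H^i(G;\Z G)\neq 0\};
$$
see Dranishnikov \cite{Dr1} or Lemma \ref{contr} below. The number $n(G)$ equals the virtual cohomological dimension $\vcd G$ whenever the latter is finite \cite[VIII.6.7]{Br1}. If $G$ acts geometrically on a proper CAT(0) space $X$, then $n(G)=\dim\partial X+1$, by Geoghegan and Ontaneda \cite{GO}, who extended work of Bestvina and Mess \cite{BM}.

The problem is to decide when $\asdim G=n(G)$; compare \cite{Gr,BD,Dr1,Dr2}. Buyalo and Lebedeva \cite{BL} proved the equality for hyperbolic groups, and Lebedeva \cite{Le} for their products. For other nonpositively curved groups the upper bounds come from explicit covers, and need not meet $n(G)$. For a right-angled Coxeter group the bound is the dimension of the Davis complex (Dranishnikov \cite{Dr2}), and for a CAT(0) cube complex it is its dimension (Wright \cite{Wr}). For bounds on general Coxeter groups see \cite{DJ,Ts}. To our knowledge the equality was open even for right-angled Coxeter groups.

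We prove it for every group of finite asymptotic dimension that admits a \emph{system of projections} onto spheres (Definition \ref{def}). CAT(0), automatic, systolic, Helly and hierarchically hyperbolic groups all admit such systems.

\begin{wtw}[Theorem \ref{main} in Section \ref{dim}]
If a finitely generated group $G$ admits a system of projections and $\asdim G<\infty$, then $\asdim G=n(G)$.
\end{wtw}

Finiteness of $\asdim G$ is a hypothesis here, and we do not prove it for any new group. The theorem turns any finite bound into the exact value.

\begin{wtw}[Corollary \ref{cat} in Section \ref{dim}]
If $G$ acts geometrically on a proper CAT(0) space $X$, then $\asdim G$ is either infinite or equal to $\dim\partial X+1$. The second case holds whenever $X$ is a CAT(0) cube complex.
\end{wtw}

\begin{wtw}[Corollary \ref{cox} in Section \ref{dim}]
For every finitely generated Coxeter group $W$ one has $\asdim W=\vcd W$.
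\end{wtw}

Our projections onto spheres are loose analogues of those of Osajda \cite{O}. He describes the boundary of a $7$-systolic complex as the inverse limit of its spheres, and reads properties of the boundary off the projections between them. We use such projections to carry the dimension at infinity back to all large scales (Section \ref{proj}). In \cite{O} the projections contract distances by a definite factor, which is impossible in the presence of flats. We use a weaker contraction, which survives. If a cochain is concentrated near every $L$-th sphere, then averaging its pull-backs under $L$ consecutive projections divides its size by a fixed multiple of $L$.

The topological part follows Dranishnikov \cite{Dr1}, who showed that a finite asymptotic dimension is detected by \emph{bounded} integral cochains. The final step of our proof is a version of his theorem. The vanishing of $H^i(G;\Z G)$ only yields integral primitives that may be very large, and for general metric spaces this is a true obstacle \cite{Dr1}. The new step is Proposition \ref{round} in Section \ref{coc}, where the projections are used to round real cocycles of degree $n(G)$ to integral ones with a small error.

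\section{Preliminaries}

Throughout, $G$ is a finitely generated group with a word metric $d$. We denote by $P_r$ the Rips complex, whose simplices are the subsets of $G$ of diameter at most $r$.

\subsection{Asymptotic dimension}\label{asd}
Simplicial complexes carry the $\ell^1$-metric of barycentric coordinates. A map from $G$ to a simplicial complex is \emph{cobounded} if the preimages of open stars of vertices have uniformly bounded diameters. We use the standard descriptions of asymptotic dimension (see \cite{Gr} and \cite[Theorem 19]{BD}) in the following form.

\begin{prop}\label{char}
The following are equivalent.
\begin{enumerate}
\item $\asdim G\le N$.
\item For every $R$ there is a map $\nu\colon G\to G$, at bounded distance from the identity, that takes at most $N+1$ values on each set of diameter at most $R$.
\item For every $\epsilon>0$ there is a cobounded $\epsilon$-Lipschitz map from $G$ to a simplicial complex of dimension at most $N$.
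\end{enumerate}
\end{prop}

Let $\psi\colon G\to K$ be as in (3), and let $D$ bound the diameters of the preimages of open stars. We may assume that each simplex of $K$ is a face of the carrier of some $\psi(x)$. For a vertex $y$ of $K$ choose a point $\kappa(y)$ in the preimage of its open star. Then $\kappa\colon K\to P_{2D}$ is simplicial, and $d(x,\kappa(y))\le D$ for every vertex $y$ of the carrier of $\psi(x)$. Pushing $\psi(x)$ forward by $\kappa$ gives probability measures $\mu(x)$ on $G$ with
\begin{equation}\label{mu}
\supp\mu(x)\subset B(x,D),\qquad \|\mu(x)-\mu(x')\|_1\le\epsilon\, d(x,x').
\end{equation}

\subsection{Controlled chains}
The formalism below is standard; compare Kapovich and Kleiner \cite{KK}.

Let $C_*$ be the oriented chain complex of the full simplex with vertex set $G$. We write its simplices as $x_0\wedge\dots\wedge x_i$, and orient them using a fixed total order on $G$. The \emph{norm} of a chain is its $\ell^1$-norm.

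A map $\alpha$ from $G$ to the finitely supported probability measures on $G$ induces a chain map over the reals,
$\alpha_*(x_0\wedge\dots\wedge x_i)=\alpha(x_0)\wedge\dots\wedge\alpha(x_i)$.
For two such maps the prism operator
$$
T_{\alpha,\beta}(x_0\wedge\dots\wedge x_i)=\sum_{j=0}^i(-1)^j\beta(x_0)\wedge\dots\wedge\beta(x_j)\wedge\alpha(x_j)\wedge\dots\wedge\alpha(x_i),
$$
where $x_0<\dots<x_i$, satisfies $\partial T_{\alpha,\beta}+T_{\alpha,\beta}\partial=\alpha_*-\beta_*$. It sends an $i$-simplex to a chain of norm at most $i+1$. If $\alpha$ and $\beta$ are maps $G\to G$, all these operators are integral.

Suppose now that $G$ is of type $FP_\infty$. Fix a resolution $F_*\to\Z$ by finitely generated free $\Z G$-modules, with $F_0=\Z G$, and fix their bases. The translates $ge$ of basis elements are called \emph{cells}, and $ge$ is \emph{located} at $g$. Cochains on $F$ are functions on cells. The finitely supported integral cochains compute $H^*(G;\Z G)$.

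A homomorphism between two of the groups $F_i$, $C_j$ is \emph{controlled} if for every $r$ there is $r'$ with the following property. The image of each cell, or of each simplex of diameter at most $r$, has norm at most $r'$ and lies within distance $r'$ of that cell or simplex. The transpose of a homomorphism $A$ is denoted by $A^*$.

\begin{lem}\label{maps}
There are controlled chain maps $\iota\colon F_*\to C_*$ and $s\colon C_*\to F_*$, and controlled homotopies $h$ and $h'$, such that
$$
\partial h+h\partial=1-\iota s\ \text{ on } C_*,\qquad \partial h'+h'\partial=1-s\iota\ \text{ on } F_*.
$$
\end{lem}
\begin{proof}
In degree $0$ both complexes equal $\Z G$, and we let $\iota$ and $s$ be the identity. Both complexes are acyclic, so the four operators can be built by induction on the degree. The value on a generator is a filling of a cycle that is already defined. Up to translation there are only finitely many cycles of a given degree with bounded norm and bounded diameter. Choosing one filling for each translation class keeps the operators controlled.
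\end{proof}

For a real cochain $f$ we write $f=\lfloor f\rfloor+\{f\}$, taking integer and fractional parts on each generator. Neither part has larger support than $f$, and $\|\{f\}\|_\infty\le 1$.

\section{Projections onto spheres}\label{proj}

\begin{de}\label{def}
A \emph{system of projections} on $G$ consists of a function $|\cdot|\colon G\to\{0,1,2,\dots\}$, called the \emph{height}, and of maps $\pi_j\colon G\to G$, $j=0,1,2,\dots$, such that for some integer $\lambda\geq 1$:
\begin{enumerate}
\item $\pi_0$ is constant, and $\pi_j(x)=x$ for $j\ge|x|$;
\item $d(\pi_j(x),\pi_{j+1}(x))\le\lambda$ for all $x$ and $j$;
\item the height and all the maps $\pi_j$ are $\lambda$-Lipschitz;
\item the height of $\pi_j(x)$ differs from $j$ by at most $\lambda$ whenever $j\le |x|$.
\end{enumerate}
\end{de}

Thus $\pi_j$ projects the outside of the $j$-th ball onto a neighbourhood of the $j$-th sphere. No equivariance is required.

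\begin{lem}\label{ex}
A group $G$ admits a system of projections in each of the following cases.
\begin{enumerate}
\item $G$ acts metrically properly and coboundedly on a geodesic space $X$ with a base point $\xi$, and there are unit speed geodesics $\gamma_p$ from $\xi$ to the points $p\in X$ (constant after reaching $p$) and a constant $A$ with
$d(\gamma_p(t),\gamma_{p'}(t))\le A\, d(p,p')+A$ for all $p,p',t$.
\item $G$ is automatic.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Put $|1|=0$ and $|x|=\lceil d(\xi,x\xi)\rceil+1$ for $x\ne1$. Let $\pi_0(x)=1$, and $\pi_j(x)=x$ for $j\ge|x|$. For the remaining $j$ choose $\pi_j(x)$ so that $\pi_j(x)\xi$ is uniformly close to $\gamma_{x\xi}(j)$. These two points are then uniformly close for all $j$. The four conditions follow, since the orbit map is a quasi-isometry.

(2) Take an automatic structure in which each $x$ is represented by a unique word $w_x$ \cite[Section 2.5]{E}. Let $|x|$ be the length of $w_x$, and let $\pi_j(x)$ be the element represented by its prefix of length $\min(j,|x|)$. Conditions (1) and (2) are clear. Condition (3) consists of the fellow traveller property and the bounded length difference lemma \cite[Section 2.3]{E}. A prefix of $w_x$ of length $j$ extends to an accepted word $w_y$ by adding a bounded number of letters. Hence $|y|-j$ and $d(y,\pi_j(x))$ are bounded, and (4) follows from (3).
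\end{proof}

Case (1) includes CAT(0) groups. It also includes groups acting properly and coboundedly on injective spaces, which have conical geodesic bicombings by Lang \cite{La}. Hierarchically hyperbolic groups have such actions \cite{HHP}. Case (2) includes systolic groups \cite{JS} and Helly groups \cite{CCGHO}.

For the rest of this section $G$ carries a system of projections. Let
$$
\phi_t(x)=\pi_{\max(|x|-t,0)}(x),\qquad t=0,1,2,\dots,
$$
be the projection by $t$ spheres inwards. Then $\phi_0$ is the identity, each $\phi_t$ is $(\lambda+\lambda^2)$-Lipschitz, and $d(\phi_t(x),\phi_{t+1}(x))\le\lambda$. The height of $\phi_t(x)$ is within $\lambda$ of $\max(|x|-t,0)$, and $\phi_t(x)$ is the value of $\pi_0$ when $t\ge|x|$.

Put $T_t=T_{\phi_t,\phi_{t+1}}$. For a reduced cycle $z$ in $P_r$, the chain $\sum_tT_tz$ is a finite sum with boundary $z$. It lies in a Rips complex whose parameter depends only on $r$. By Brown's criterion \cite{Br2}, $G$ is of type $FP_\infty$, so Lemma \ref{maps} applies. The height $|e|$ of a cell $e$ is the height of its location.

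\begin{lem}\label{flow}
There are chain maps $\Phi_t\colon F_*\to F_*$ and homotopies $E_t$, $t\ge0$, with
$$
\Phi_0=1,\qquad \partial E_t+E_t\partial=\Phi_t-\Phi_{t+1},
$$
such that for every $m$ there is a constant $c$ with the following properties, for all $t$ and all cells $e$ of dimension at most $m$.
\begin{enumerate}
\item The chains $\Phi_te$ and $E_te$ have norm at most $c$.
\item Their cells lie within distance $\lambda t+c$ of $e$, and have heights within $c$ of $\max(|e|-t,0)$.
\item $\Phi_te=0$ if $\dim e\ge1$ and $t\ge|e|+c$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $E_0=h'+sT_0\iota$, and for $t\ge1$ put $\Phi_t=s(\phi_t)_*\iota$ and $E_t=sT_t\iota$. The homotopy relations follow from Lemma \ref{maps}. Let $e$ be located at $x$. The chains $(\phi_t)_*\iota e$ and $T_t\iota e$ have bounded norm and lie within a bounded distance of $\phi_t(x)$, with bounds independent of $t$. Since $s$ is controlled, (1) and (2) follow. For $t\ge|e|+c$ the map $\phi_t$ is constant on the vertices of $\iota e$, which gives (3).
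\end{proof}

\section{Cocycles}\label{coc}

In this section $G$ is an infinite group with a system of projections and with $N_0=\asdim G<\infty$. We write $n=n(G)$.

\begin{lem}\label{contr}
We have $1\le n\le N_0$. There are controlled homomorphisms $k\colon F_i\to F_{i+1}$, $n\le i\le N_0+1$, such that $\partial k+k\partial=1$ on $F_i$ for $n<i\le N_0+1$.
\end{lem}
\begin{proof}
Let $i>N_0$. Choose $R$ such that $\iota(F_i)$ consists of chains in $P_R$, and take $\nu$ as in Proposition \ref{char}(2). Then $\nu_*\iota=0$ on $F_i$. So the controlled operator $k=h'+sT_{\mathrm{id},\nu}\iota$ satisfies
$$
\partial k+k\partial=1-s\nu_*\iota=1\quad\text{on } F_i.
$$
Transposes of controlled operators on $F$ preserve finite supports, hence $H^i(G;\Z G)=0$.

Let $m\ge0$ be the least integer such that $H^i(G;\Z G)=0$ for all $i>m$. Then $m\le N_0$. We start from the operators just found for $i=N_0+1$, and descend.

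Suppose that $\partial k+k\partial=1$ on $F_{i+1}$, where $i>m$. Let $e^*$ be the indicator of an $i$-cell $e$. Then $e^*-k^*\delta e^*$ is a finitely supported cocycle, so it equals $\delta\beta_e$ for a finitely supported integral cochain $\beta_e$. These cocycles have bounded values and are supported at a bounded distance from $e$. Up to translation there are finitely many of them, so the $\beta_e$ can be chosen with the same two properties. Define $k$ on $F_{i-1}$ by $k^*e^*=\beta_e$. It is controlled, and $\partial k+k\partial=1$ on $F_i$.

The operator $q=1-\partial k$ on $F_m$ satisfies
$$
q\partial=\partial-\partial(1-\partial k)=0.
$$
Suppose that $m=0$. All $0$-cells are homologous, so $q$ sends them to one and the same chain. This chain has augmentation $1$, so it is nonzero. As $q$ is controlled, $G$ is finite, a contradiction. Thus $m\ge1$ and $m=n$.
\end{proof}

We keep the controlled operator $q=1-\partial k$ on $F_n$. For an arbitrary $n$-cochain $f$,
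\begin{equation}\label{top}
q^*f\text{ is a cocycle,}\qquad\text{and}\qquad q^*f=f\text{ if $f$ is a cocycle.}
\end{equation}
This allows us to cut $n$-cocycles into pieces, as if there were no cells of dimension above $n$.

\begin{prop}\label{round}
Let $n\le i\le N_0$. For every $\epsilon>0$ there is $\rho$ such that every real $i$-cocycle $v$ on $F$ can be written as
$$
v=u+w+\delta\theta,
$$
where $u$ is an integral cocycle, $w$ is a real cocycle with $\|w\|_\infty\le\epsilon$, $\theta$ is a real cochain, and $u,w,\theta$ are supported within distance $\rho$ of $\supp v$.
\end{prop}
\begin{proof}
If $i>n$, then $v=\delta k^*v$ and we take $u=w=0$. So let $i=n$.

Take an integer $c\ge1$ as in Lemma \ref{flow} for $m=n$. Enlarge it so that, for each $n$-cell $e$, the chains $\partial e$ and $qe$ have norm at most $c$ and their cells have heights within $c$ of $|e|$. Fix an integer $L>8c$.

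\emph{Step 1: cutting into annuli.} For $j\ge0$ let $\chi_j$ be the indicator of the cells with $jL\le|e|<(j+1)L$. Let $\zeta_j$ be the indicator of the cells with $|e|<(j+1)L+c$. Put
$$
v_j=q^*(\chi_jv),\qquad \theta_j=\sum_{t=0}^{2L-1}E_t^*v_j.
$$
By \eqref{top} the $v_j$ are cocycles and $\sum_jv_j=v$. The cocycle $v_j$ vanishes outside the heights $jL-c\le|e|<(j+1)L+c$. By Lemma \ref{flow}(2), $\theta_j$ vanishes at heights below $jL-2c$. In particular all sums over $j$ below are locally finite.

We have $\delta\theta_j=v_j-\Phi_{2L}^*v_j$. Let $e$ be an $n$-cell with $|e|<(j+1)L+c$. If $j=0$, then $\Phi_{2L}e=0$ by Lemma \ref{flow}(3). If $j\ge1$, then the cells of $\Phi_{2L}e$ have heights at most $(j-1)L+2c<jL-c$. In both cases $v_j(\Phi_{2L}e)=0$. Therefore
\begin{equation}\label{slab}
\zeta_j\,\delta\theta_j=v_j.
\end{equation}

\emph{Step 2: rounding in each annulus.} Define
$$
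u=\sum_jq^*\big(\zeta_j\,\delta\lfloor\theta_j\rfloor\big).
$$
This is an integral cocycle. By \eqref{top} and \eqref{slab},
$$
v-u=\sum_jq^*\big(\zeta_j\,\delta\{\theta_j\}\big).
$$
Put $\omega_j=\zeta_j\,\delta\{\theta_j\}-\delta(\zeta_j\{\theta_j\})$. If $\partial e=\sum_\tau[e:\tau]\,\tau$, then
$$
\omega_j(e)=\sum_\tau[e:\tau]\,\big(\zeta_j(e)-\zeta_j(\tau)\big)\,\{\theta_j\}(\tau).
$$
So $\|\omega_j\|_\infty\le c$, and $\omega_j$ is supported at heights within $2c$ of $(j+1)L$. These supports are pairwise disjoint. Since $q^*$ fixes coboundaries,
$$
v=u+\omega+\delta\Big(\sum_j\zeta_j\{\theta_j\}\Big),\qquad\text{where }\ \omega=q^*\sum_j\omega_j.
$$
The cocycle $\omega$ satisfies $\|\omega\|_\infty\le c^2$. It is supported at heights within $3c$ of the positive multiples of $L$.

\emph{Step 3: averaging the projections.} Put
$$
w=\frac1L\sum_{t=0}^{L-1}\Phi_t^*\omega.
$$
If $\omega(\Phi_te)\ne0$, then $\max(|e|-t,0)$ is within $4c$ of a positive multiple of $L$. As $L>8c$, this maximum is $|e|-t$. For a given $e$ this happens for at most $8c+1$ values of $t$ in $\{0,\dots,L-1\}$. Hence
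$$
\|w\|_\infty\le c^3(8c+1)/L,
$$
which is at most $\epsilon$ for large $L$. Moreover
$$
\omega-w=\delta\Big(\frac1L\sum_{t=0}^{L-1}\sum_{t'<t}E_{t'}^*\omega\Big).
$$
This gives the required decomposition.

Each cochain above is obtained from $v$ in a bounded number of steps. A step either does not enlarge supports, or applies $\delta$, $q^*$, $\Phi_t^*$ or $E_t^*$ with $t<2L$. So all the supports lie within a distance of $\supp v$ that depends only on $L$.
\end{proof}

We now pass to Rips complexes. What matters in the next statement is that the bound on $a$ does not depend on $r$.

\begin{prop}\label{prim}
Let $n<N\le N_0$. For every $r$ there is $R\ge r$ with the following property. If $z$ is an integral $N$-cocycle on $P_R$ with $\|z\|_\infty\le1$, then there is an integral $(N-1)$-cochain $a$ on $P_r$ such that
$$
\delta a=z\ \text{ on }P_r,\qquad\|a\|_\infty\le 2N+2,
$$
and every simplex of $\supp a$ is at distance at most $R$ from a simplex of $\supp z$.
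\end{prop}
\begin{proof}
Note that $N\ge2$. The operator $\Gamma=h+\iota ks$ on $C_{N-1}$ and $C_N$ is integral and controlled. By Lemmas \ref{maps} and \ref{contr},
\begin{equation}\label{gamma}
\partial\Gamma+\Gamma\partial=1\quad\text{on }C_N.
\end{equation}

We choose constants in the following order, considering only simplices and cells of dimension at most $N$.
\begin{itemize}
\item Take $\epsilon>0$ such that $s$ sends simplices of $P_r$ to chains of norm at most $1/\epsilon$.
\item Take $r_1\ge r$ such that $\iota$ sends cells, and $h$ sends simplices of $P_r$, to chains in $P_{r_1}$.
\item Take $r_2\ge\max(r_1,1)$ such that $\Gamma$ sends the $(N-1)$-simplices and $N$-simplices of $P_{r_1}$ to chains in $P_{r_2}$ of norm at most $r_2$.
\item Using \eqref{mu}, take measures $\mu(x)$ supported in balls $B(x,D)$, with $\|\mu(x)-\mu(x')\|_1\le1/r_2$ whenever $d(x,x')\le r_2$.
\end{itemize}
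Let $R\ge r_2+2D$.

\emph{An integral primitive.} By \eqref{gamma}, $\delta\Gamma^*z=z$ on $P_{r_1}$.

\emph{A bounded real primitive.} Let $\bar z=(\mu_*)^*z$. This is a cocycle on $P_{r_2}$. We have
$$
\mu(x_0)\wedge\dots\wedge\mu(x_N)=\mu(x_0)\wedge(\mu(x_1)-\mu(x_0))\wedge\dots\wedge(\mu(x_N)-\mu(x_0)),
$$
so $\|\bar z\|_\infty\le1/r_2$. On $P_{r_2}$ we have $z-\bar z=\delta T_{\mathrm{id},\mu}^*z$, and $\|T_{\mathrm{id},\mu}^*z\|_\infty\le N$. Thus the cochain
$$
b=T_{\mathrm{id},\mu}^*z+\Gamma^*\bar z
$$
on $P_{r_1}$ satisfies $\delta b=z$ and $\|b\|_\infty\le N+1$.

\emph{Comparing the two.} The difference $v=\Gamma^*z-b$ is a real $(N-1)$-cocycle on $P_{r_1}$. So $\iota^*v$ is a cocycle on $F$, of degree $N-1\ge n$. By Proposition \ref{round}, $\iota^*v=u+w+\delta\theta$ with $u$ an integral cocycle and $\|w\|_\infty\le\epsilon$. On $P_r$ we get
$$
v=s^*\iota^*v+\delta h^*v=s^*u+s^*w+\delta\eta,\qquad\text{where }\ \eta=s^*\theta+h^*v.
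$$
Put
$$
a=\Gamma^*z-s^*u-\delta\lfloor\eta\rfloor=b+s^*w+\delta\{\eta\}.
$$
The first expression shows that $a$ is integral and that $\delta a=z$. The second shows that $\|a\|_\infty\le(N+1)+1+N$.

Every operation used moves supports by an amount that depends only on the constants chosen before $R$. Enlarging $R$ gives the last assertion.
\end{proof}

\section{Asymptotic dimension}\label{dim}

\begin{tw}\label{main}
If a finitely generated group $G$ admits a system of projections and $\asdim G<\infty$, then $\asdim G=n(G)$.
\end{tw}
\begin{proof}
For a finite group both numbers are $0$. Let $G$ be infinite and put $N=\asdim G$. By Lemma \ref{contr}, $1\le n(G)\le N$. Suppose that $N>n(G)$. We will show that $\asdim G\le N-1$, which is a contradiction.

Fix $\epsilon>0$ and a cobounded $\epsilon$-Lipschitz map $\psi\colon G\to K$, with $\dim K\le N$. Let $D$ and $\kappa\colon K\to P_r$, $r=2D$, be as in Section \ref{asd}. Take $R\ge r$ from Proposition \ref{prim}. Choose $\nu\colon G\to G$, at bounded distance from the identity, taking at most $N+1$ values on sets of diameter at most $5R$. Let $M$ be the complex whose simplices are the images under $\nu$ of such sets. Then $\dim M\le N$, and $g=\nu\kappa\colon K\to M$ is simplicial.

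The indicator of an oriented $N$-simplex $\Delta$ of $M$ is a cocycle. Let $z_\Delta$ be its pull-back to $P_R$ under $\nu$. Let $a_\Delta$ be the primitive of $z_\Delta$ given by Proposition \ref{prim}.

Say that $\Delta$ is \emph{near} a simplex $\tau$ of $K$ if $\kappa(\tau)$ is at distance at most $R$ from a simplex $\sigma$ of $P_R$ with $\nu(\sigma)=\Delta$. We note three facts.
\begin{enumerate}
\item If $\Delta$ is near a face of $\tau$, then it is near $\tau$.
\item If $\Delta$ is not near $\tau$, then $z_\Delta$ and $a_\Delta$ vanish on the images under $\kappa$ of all faces of $\tau$.
\item At most one $\Delta$ is near $\tau$, and for this one $g(\tau)\subset\Delta$.
\end{enumerate}
The first two follow from the definition and from Proposition \ref{prim}. For the third, let $\sigma$ and $\sigma'$ witness that $\Delta$ and $\Delta'$ are near $\tau$. The set $\sigma\cup\sigma'\cup\kappa(\tau)$ has diameter at most $5R$. So $\Delta\cup\Delta'\cup g(\tau)$ has at most $N+1$ vertices, which proves (3).

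We modify $g$ to a map $g'\colon K\to M^{(N-1)}$. It agrees with $g$ on the $(N-2)$-skeleton, and on each simplex that has no $\Delta$ near it. Such a simplex is mapped into $M^{(N-1)}$, by (2).

Let $\tau$ be an $(N-1)$-simplex with $\Delta$ near it. Then $g$ maps $\tau$ into the sphere $\partial\Delta$, of dimension $N-1\ge1$. Choose $g'\colon\tau\to\partial\Delta$ equal to $g$ on $\partial\tau$, so that the difference of $g'$ and $g$ on $\tau$ has degree $-a_\Delta(\kappa_*\tau)$.

Let $\tau$ be an $N$-simplex with $\Delta$ near it. By (1)--(3), $g'$ maps $\partial\tau$ to $\partial\Delta$, with degree
$$
z_\Delta(\kappa_*\tau)-a_\Delta(\partial\kappa_*\tau)=0.
$$
So it extends to a map $\tau\to\partial\Delta$.

Each of these problems is determined by a simplicial map between two simplices of dimension at most $N$, and by at most $N+1$ integers of absolute value at most $2N+2$. Order the vertices of $K$ and of $M$, and solve isomorphic problems by the same piecewise linear map. Then $g'$ is $A$-Lipschitz on every simplex, where $A\ge1$ depends only on $N$.

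It follows that $g'$ is $2A$-Lipschitz on $K$. Indeed, let $p,p'\in K$. If their carriers are disjoint, then their distance is $2$, the largest possible. Otherwise the normalized coordinatewise minimum of $p$ and $p'$ lies in both carriers, at distance at most $\|p-p'\|_1$ from each of the two points.

Hence $g'\psi\colon G\to M^{(N-1)}$ is $2A\epsilon$-Lipschitz. It is also cobounded. To see this, let $y$ be a vertex of the carrier of $\psi(x)$. The point $g'\psi(x)$ lies in a simplex of $M$ containing $\nu\kappa(y)$. The vertex sets of simplices of $M$ are uniformly bounded in $G$, and $d(x,\kappa(y))\le D$. So all vertices of the carrier of $g'\psi(x)$ are uniformly close to $x$.

Since $\epsilon$ was arbitrary, Proposition \ref{char} gives $\asdim G\le N-1$.
\end{proof}

\begin{cor}\label{cat}
If $G$ acts geometrically on a proper CAT(0) space $X$, then $\asdim G$ is either infinite or equal to $\dim\partial X+1$. The second case holds whenever $X$ is a CAT(0) cube complex.
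\end{cor}
\begin{proof}
We may assume that $G$ is infinite. It admits a system of projections, by Lemma \ref{ex}. The group $H^i(G;\Z G)$ is the reduced \v Cech cohomology of $\partial X$ in degree $i-1$, and by \cite{GO} this cohomology is nonzero in degree $\dim\partial X$. So $n(G)=\dim\partial X+1$, and Theorem \ref{main} applies. A cocompact CAT(0) cube complex is finite dimensional, so it has finite asymptotic dimension by \cite{Wr}.
\end{proof}

\begin{cor}\label{cox}
For every finitely generated Coxeter group $W$ one has $\asdim W=\vcd W$. If $\mathcal N$ is the nerve of $W$, this number is the largest $i$ such that $\widetilde H^{i-1}(\mathcal N\setminus\sigma;\Z)\ne0$ for some closed, possibly empty, simplex $\sigma$ of $\mathcal N$.
\end{cor}
\begin{proof}
The group $W$ acts geometrically on its Davis complex, which is CAT(0) by Moussong's theorem \cite[Chapter 12]{Da}. It has finite asymptotic dimension by Dranishnikov and Januszkiewicz \cite{DJ}. Its virtual cohomological dimension is finite and is given by the stated formula \cite[Section 8.5]{Da}. Apply Theorem \ref{main}.
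\end{proof}

\begin{cor}\label{other}
The equality $\asdim G=n(G)$ holds for every hierarchically hyperbolic group, and for every group acting geometrically on the Davis realization of a building. A group acting geometrically on a $2$-dimensional systolic complex has asymptotic dimension at most $2$.
\end{cor}
\begin{proof}
All these groups admit systems of projections, by Lemma \ref{ex} and the comments following it; buildings are CAT(0) by \cite[Chapter 18]{Da}. Finiteness of the asymptotic dimension is due, respectively, to Behrstock, Hagen and Sisto \cite{BHS}, to Dymara and Schick \cite{DS}, and to Blufstein, Chepoi, Gui and Osajda \cite{BCGO}. In the last case $n(G)\le2$, because systolic complexes are contractible \cite{JS}.
\end{proof}

\begin{rems}
{\bf 1)} Let $W$ be a right-angled Coxeter group whose nerve is an acyclic flag $2$-complex. The bounds of \cite{Dr2} and \cite{Wr}, applied to the Davis complex, give $\asdim W\le3$. No subcomplex of the nerve has cohomology in degree $2$, so Corollary \ref{cox} gives $\asdim W\le2$.

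{\bf 2)} The gain can be arbitrarily large. Let $p_1,\dots,p_m$ be distinct primes. Let $W_j$ be a right-angled Coxeter group whose nerve is a flag triangulation of a disc attached to a circle by a map of degree $p_j$. Then $\asdim W_j=3$, and the Davis complex of $W=W_1\times\dots\times W_m$ has dimension $3m$. By the formula of Davis \cite[Section 8.5]{Da}, $H^3(W_j;\Z W_j)$ is a $p_j$-torsion group. The K\"unneth formula, localized at each prime, gives $n(W)\le2m+1$. Hence $\asdim W\le 2m+1$. For hyperbolic factors this follows from \cite{Le}; here the triangulations are arbitrary.

{\bf 3)} Some geometric hypothesis is needed in Proposition \ref{round}, at least for metric spaces. Dranishnikov \cite{Dr1} constructed a space $X$ of bounded geometry whose finite asymptotic dimension is larger than the dimension detected by coarse cohomology. In his example $\asdim(X\times\mathbb R)=\asdim X$, so an additional line absorbs the difference. In our proof the direction of the projections plays the part of that line.
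\end{rems}

\begin{que}
Is the Assouad--Nagata dimension of a finitely generated Coxeter group also equal to its virtual cohomological dimension?
\end{que}

\begin{thebibliography}{CCGHO}

\bibitem[BHS]{BHS} Behrstock J., Hagen M. F., Sisto A., \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. Lond. Math. Soc. 114 (2017), 890--926.

\bibitem[BD]{BD} Bell G., Dranishnikov A., \emph{Asymptotic dimension}, Topology Appl. 155 (2008), 1265--1296.

\bibitem[BM]{BM} Bestvina M., Mess G., \emph{The boundary of negatively curved groups}, J. Amer. Math. Soc. 4 (1991), 469--481.

\bibitem[BCGO]{BCGO} Blufstein M., Chepoi V., Gui H., Osajda D., \emph{Assouad--Nagata dimension of systolic complexes with almost flat intervals}, arXiv:2611.05763.

\bibitem[Br1]{Br1} Brown K. S., \emph{Cohomology of groups}, Graduate Texts in Mathematics 87, Springer, 1982.

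\bibitem[Br2]{Br2} Brown K. S., \emph{Finiteness properties of groups}, J. Pure Appl. Algebra 44 (1987), 45--75.

\bibitem[BL]{BL} Buyalo S., Lebedeva N., \emph{Dimensions of locally and asymptotically self-similar spaces}, St. Petersburg Math. J. 19 (2008), 45--65.

\bibitem[CCGHO]{CCGHO} Chalopin J., Chepoi V., Genevois A., Hirai H., Osajda D., \emph{Helly groups}, Geom. Topol. 29 (2025), 1--70.

\bibitem[Da]{Da} Davis M. W., \emph{The geometry and topology of Coxeter groups}, Princeton University Press, 2008.

\bibitem[Dr1]{Dr1} Dranishnikov A., \emph{Cohomological approach to asymptotic dimension}, Geom. Dedicata 141 (2009), 59--86.

\bibitem[Dr2]{Dr2} Dranishnikov A., \emph{On asymptotic dimension of amalgamated products and right-angled Coxeter groups}, Algebr. Geom. Topol. 8 (2008), 1281--1293.

\bibitem[DJ]{DJ} Dranishnikov A., Januszkiewicz T., \emph{Every Coxeter group acts amenably on a compact space}, Topology Proc. 24 (1999), 135--141.

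\bibitem[DS]{DS} Dymara J., Schick T., \emph{Buildings have finite asymptotic dimension}, Russ. J. Math. Phys. 16 (2009), 409--412.

\bibitem[E]{E} Epstein D. B. A., Cannon J. W., Holt D. F., Levy S. V. F., Paterson M. S., Thurston W. P., \emph{Word processing in groups}, Jones and Bartlett, 1992.

\bibitem[GO]{GO} Geoghegan R., Ontaneda P., \emph{Boundaries of cocompact proper CAT(0) spaces}, Topology 46 (2007), 129--137.

\bibitem[Gr]{Gr} Gromov M., \emph{Asymptotic invariants of infinite groups}, London Math. Soc. Lecture Note Ser. 182, Cambridge University Press, 1993.

\bibitem[HHP]{HHP} Haettel T., Hoda N., Petyt H., \emph{Coarse injectivity, hierarchical hyperbolicity and semihyperbolicity}, Geom. Topol. 27 (2023), 1587--1633.

\bibitem[JS]{JS} Januszkiewicz T., \'Swi{\c a}tkowski J., \emph{Simplicial nonpositive curvature}, Publ. Math. Inst. Hautes \'Etudes Sci. 104 (2006), 1--85.

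\bibitem[KK]{KK} Kapovich M., Kleiner B., \emph{Coarse Alexander duality and duality groups}, J. Differential Geom. 69 (2005), 279--352.

\bibitem[La]{La} Lang U., \emph{Injective hulls of certain discrete metric spaces and groups}, J. Topol. Anal. 5 (2013), 297--331.

\bibitem[Le]{Le} Lebedeva N., \emph{Dimensions of products of hyperbolic spaces}, St. Petersburg Math. J. 19 (2008), 107--124.

\bibitem[O]{O} Osajda D., \emph{Ideal boundary of $7$-systolic complexes and groups}, Algebr. Geom. Topol. 8 (2008), 81--99.

\bibitem[Ts]{Ts} Tselekidis P., \emph{Asymptotic dimension of Artin groups and a new upper bound for Coxeter groups}, arXiv:2203.05746.

\bibitem[Wr]{Wr} Wright N., \emph{Finite asymptotic dimension for CAT(0) cube complexes}, Geom. Topol. 16 (2012), 527--554.

\end{thebibliography}

\end{document}
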